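\documentclass[11pt]{amsart}
\usepackage{a4wide,amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\theoremstyle{definition}
\newtheorem{definition}{Definition}
\newtheorem{remark}{Remark}

\def\p{\varphi}
\def\po{\varphi^\circ}
\def\R{\mathbb{R}}
\def\Z{\mathbb{Z}}
\def\PP{\mathbb{P}}
\def\e{\varepsilon}
\def\F{\mathcal{F}}
\def\Div{\mathrm{div}\,}
\def\diam{\mathrm{diam}\,}
\newcommand{\step}[1]{\smallskip\noindent{\it Step #1.}}

\begin{document}

\title[Grayson's theorem for crystalline flows]{Grayson's theorem for planar
anisotropic and crystalline curvature flow}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We extend the theorems of Gage--Hamilton and Grayson to the planar curvature flow
associated with an arbitrary norm $\p$, crystalline norms included. A rectifiable
Jordan curve becomes $\p$-regular at once, stays so until it shrinks to a point, and
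is convex from some earlier time on. Its limit shape is the Wulff shape or, when this
is a parallelogram, a parallelogram with the same side directions. We also allow any
norm as a mobility. Regularity and collapse to a point then always hold. Convexity and
convergence hold whenever a symmetric convex self-similar solution exists, and
otherwise the isoperimetric ratio blows up. The proof follows chords backward in time,
and uses a monotone functional of the widths of a nonconvex curve.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

We study the long-time behaviour of a Jordan curve $\partial E(t)$ which moves in the
plane with inner normal velocity
\begin{equation}\label{law}
V=\psi(\nu)\,\kappa_\p ,
\end{equation}
where $\nu$ is the outer normal and $\kappa_\p$ is the anisotropic curvature. Our only
assumptions are:
\begin{enumerate}
\item[i)] the anisotropy $\p$ and the mobility $\psi$ are norms on $\R^2$;
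\item[ii)] the initial curve is rectifiable.
\end{enumerate}
The main example is the natural mobility $\psi=\po$, the dual norm of $\p$, for which
the curve moves with speed $\kappa_\p$ along the Cahn--Hoffman direction.

In the Euclidean case, Gage and Hamilton \cite{GH} proved that convex curves shrink to
round points, and Grayson \cite{Gr} proved that embedded curves become convex before
any singularity occurs. Rough initial curves were treated by Lauer \cite{La}. For
smooth, elliptic and even anisotropies, the same description follows from work of
Angenent \cite{An}, Gage and Li \cite{Ga,GL}, Oaks \cite{Oa}, and Chou and Zhu \cite{CZ}.

When the Wulff shape is a polygon, admissible polygons evolve by a system of ordinary
differential equations \cite{Ta}. The asymptotics of convex polygons were analysed by
Stancu \cite{St} and by Andrews \cite{And}, who showed that the shape degenerates for
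some mobilities. The extinction and the convexification of nonconvex admissible
polygons are studied in \cite{GG1,Is}. Without evenness there are nonconvex
self-similar solutions \cite{IUYY}. We refer to \cite{GP} for a survey.

For a general norm, the level set flow is well posed for all times
\cite{GG2,CMP,CMNP}, but much less is known about its geometry. Regular evolutions of
convex sets were constructed in \cite{BCCN}. Chambolle and Novaga \cite{CN} proved that
an inner and outer Wulff shape condition on a plane curve persists for a short time,
also under forcing, and immersed curves are considered in \cite{MNP}. These results
leave open whether regularity lasts until extinction, and what the curve looks like
then. The smooth theory does not answer these questions by approximation, since its
constants depend on the ellipticity. Moreover, the strong maximum principle fails in
the limit. An arc whose normals lie inside the normal cone at a vertex of the Wulff
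shape does not move, however nonconvex it is, until it is consumed from its ends.

We answer both questions. Under i) and ii), the level set flow does not fatten,
satisfies an inner and outer Wulff shape condition at every positive time before
extinction, and shrinks to a point (Theorem~\ref{thmain1}). With the natural mobility,
it becomes convex in finite time and its rescalings converge to the Wulff shape. The
only exception to the last assertion is a parallelogram Wulff shape, for which the
curve ends as a homothetically shrinking parallelogram. For a general mobility, either
the same conclusions hold with another limit shape, or the isoperimetric ratio tends to
infinity, and an explicit condition on the facets decides between the two
(Theorem~\ref{thmain2}).

The proof rests on two estimates for smooth flows which do not involve the ellipticity.
For the first, we follow an arc backward in time while keeping its chord equal to a
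fixed vector. The area which it cuts off changes at a rate determined by its turning
angle, and this excludes thin necks and sharp turns. The entropy argument of \cite{GH}
then bounds the curvature. Comparison with translates goes back to the whisker lemma of
\cite{Gr} and to \cite{An,Oa}, and the relation between swept area and turning angle is
exploited in \cite{ST}. The second estimate is an inequality between area, widths and
radii of curvature for curves without necks. It shows that a variant of Firey's entropy
\cite{Fi} decreases, although the curve need not be convex, and it forces the curve to
become star-shaped about its extinction point. The inequality combines a Steiner formula
in the absence of necks, as in \cite{LNS}, with a symmetrization related to the one used
for zonoids in \cite{vH}. The limit is identified by means of \cite{BLYZ1,BLYZ2}.

Section~\ref{secdef} contains the definitions and the approximation by smooth flows.
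Section~\ref{sectools} develops the tools concerning chords and widths. In
Section~\ref{secsmooth} we prove the uniform estimates for smooth anisotropies, and in
Section~\ref{secgen} we deduce the main theorems.

\section{Wulff shape conditions and level set flows}\label{secdef}

We write $[x,y]=\det(x,y)$, $\nu(\theta)=(\cos\theta,\sin\theta)$ and $\PP=\R/\pi\Z$.
Functions of $\nu(\theta)$ are regarded as functions of $\theta$. A \emph{body} is a
compact convex set with nonempty interior, symmetric about the origin. A body $S$ has a
support function $h_S$ and a length measure $r_S=h_S''+h_S$, both defined on $\PP$, and
\begin{equation}\label{sine}
h_S(\theta)=\frac12\int_\PP|\sin(\theta-\theta')|\,dr_S(\theta'),
\qquad |S|=\int_\PP h_S\,dr_S .
\end{equation}
Every finite positive measure on $\PP$ which is not supported at one point is the length
measure of a body. We call $h_Sr_S$ the \emph{cone measure} of $S$, and we set
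$P_S(E)=\int_{\partial E}h_S(\nu)\,ds$, where $s$ is Euclidean arclength.

The Wulff shape is $W_\p=\{\p\le1\}$. Its support function is $h:=\po$, and
$P_\p:=P_{W_\p}$. We fix $c_0>0$ with $c_0<h,\psi<1/c_0$ on $\PP$. The signed
$\p$-distance from $\partial E$, negative in $E$, is denoted by $d_\p^E$. The next
notions come from \cite{BN,CN}.

\begin{definition}\label{defreg}
A set $E$ satisfies the inner $RW_\p$-condition if $\overline E$ is a union of
translates of $RW_\p$, and $(x+rW_\p)\setminus E$ is connected for all $x\in\R^2$ and
$r<R$. It satisfies the \emph{$RW_\p$-condition} if both $E$ and its complement satisfy
the inner one.

A family $E(t)$, with $t$ in a compact interval $I$, is a \emph{$\p$-regular flow} if
it satisfies the $RW_\p$-condition with a fixed $R>0$ and the following holds for some
open set $U$ containing all the curves $\partial E(t)$. The function $d=d_\p^{E(t)}$ is
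Lipschitz in $I\times U$, and there is a field $z\in\partial\po(\nabla d)$ with bounded
divergence such that $|\partial_td-\Div z|\le C|d|$ a.e.\ in $I\times U$.
\end{definition}

The behaviour of \eqref{law} is governed by the measure
\begin{equation}\label{defm}
m:=\psi\,(h''+h)\quad\text{on }\PP,\qquad \omega:=m(\PP).
\end{equation}
Its atoms correspond to the pairs of opposite facets of $W_\p$. Formally, a body $K$
generates the self-similar solution $\sqrt{2(T-t)}\,K$ exactly when its cone measure is
$m$. We distinguish three cases:
\begin{enumerate}
\item[(A)] every atom of $m$, if there is any, has mass less than $\omega/2$;
\item[(B)] $m$ consists of two atoms of mass $\omega/2$;
\item[(C)] neither (A) nor (B) holds.
\end{enumerate}

\begin{theorem}[B\"or\"oczky, Lutwak, Yang and Zhang \cite{BLYZ1,BLYZ2}]\label{thBLYZ}
In case {\rm(A)} there is exactly one body with cone measure $m$. In case {\rm(B)} the
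bodies with cone measure $m$ are the parallelograms of area $\omega$ whose normals are
given by the two atoms. In case {\rm(C)} there is no such body.
\end{theorem}

\begin{remark}\label{remnat}
If $\psi=\po$, then $m$ is the cone measure of $W_\p$. Hence (B) holds if $W_\p$ is a
parallelogram, and (A) holds otherwise.
\end{remark}

\subsection{Smooth flows}\label{ssecflows}
If $h$ is smooth and $h''+h>0$, then $\kappa_\p=(h''+h)\kappa$, where $\kappa$ is the
Euclidean curvature, and \eqref{law} reads
\begin{equation}\label{smooth}
X_t=-V\nu,\qquad V=m(\theta)\,\kappa .
\end{equation}
Here $X(p,t)$ is a counterclockwise parametrization, $1$-periodic in $p$, and
$\theta(p,t)$ is a continuous choice of the angle of $\nu$. A \emph{smooth flow} is a
solution of \eqref{smooth}, starting from a smooth Jordan curve, with $m$ positive,
real analytic and $\pi$-periodic.

By \cite{An,Oa}, it remains smooth and embedded until the area of the enclosed compact
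set $E(t)$ vanishes. Thus $|E(t)|=2\omega(T-t)$, where $T$ is the maximal time. The
convex hull of $E(t)$ decreases, and the curves are real analytic for $t>0$ \cite{Fr}.
Differentiating \eqref{smooth} gives
\begin{equation}\label{linear}
V_t=mV_{ss}+m'\kappa V_s+m\kappa^2V,\qquad
\frac d{dt}P_\p(E(t))=-\int_{\partial E(t)}V\kappa_\p\,ds .
\end{equation}
For each $x\in\R^2$, the function $(X-x)\cdot\nu+2tV$ solves the same linear equation as
$V$. Where $V\ne0$ we may use $(\theta,t)$ as local coordinates, and then
\begin{equation}\label{angle}
mV_t=V^2(V_{\theta\theta}+V).
\end{equation}
Finally, \eqref{smooth} says that each arc sweeps area at the rate $\int m\,d\theta$. A
linear map of determinant one therefore takes smooth flows to smooth flows, with
$m\,d\theta$ replaced by its image under the induced map of normal directions.

\subsection{Approximation of the level set flow}
From now on $E_0$ is the compact set bounded by a rectifiable Jordan curve, and
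\[
T:=\frac{|E_0|}{2\omega}.
\]
Let $u$ be the level set solution of \eqref{law}, in the sense of \cite{CMNP}, with
initial datum $u_0=\min\{d_\p^{E_0},1\}$. We need two facts from that paper.
\begin{enumerate}
\item Let $(h_j,\psi_j)$ be smooth elliptic norms converging to $(h,\psi)$, with
$\psi_j-\e h_j$ convex for a fixed $\e>0$. Then the corresponding viscosity solutions
converge locally uniformly to $u$.
\item For an arbitrary $\psi$, the solutions with mobility $\psi+\e h$ converge locally
uniformly to $u$ as $\e\to0$.
\end{enumerate}

\begin{definition}
An \emph{approximating sequence} is a sequence of smooth flows $E_j(t)$, $0\le t<T_j$,
with $m_j=\psi_j(h_j''+h_j)$, such that:
\begin{enumerate}
\item $h_j$ and $\psi_j$ are analytic on $\PP$ and converge uniformly to $h$ and $\psi$;
\item $X_j(\cdot,0)$ converges in $W^{1,1}(\R/\Z)$ to an injective parametrization of
$\partial E_0$.
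\end{enumerate}
We write $\p_j$, $W_j$, $P_j$ for the associated norm, Wulff shape and perimeter. Note
that $m_j\to m$ weakly, $\omega_j\to\omega$ and $T_j\to T$.
\end{definition}

\begin{lemma}\label{lemapprox}
There are two approximating sequences $E_j^\pm$, with the same $(h_j,\psi_j)$, such that
\[
E_j^-(t)\subset\{u(\cdot,t)<0\},\qquad \{u(\cdot,t)\le0\}\subset E_j^+(t)
\qquad\text{for }t<\min\{T,T_j^-\}.
\]
If $\psi=h$, one can take $\psi_j=h_j$.
\end{lemma}

\begin{proof}
Convolution with the heat kernel of $\PP$ turns a norm into an analytic elliptic norm.
We apply it to $h$ and to $\psi+\e h$, taking $\e=0$ if $\psi=h$. The two facts above and
a diagonal argument give $(h_j,\psi_j)$ whose viscosity solutions $u_j$ converge to $u$.
The convergence is uniform in $\R^2\times[0,T]$, because $u_j=1$ outside a fixed disc.

The conformal maps of the disc onto the two sides of $\partial E_0$ in the sphere take
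concentric circles to analytic Jordan curves. Since $\partial E_0$ is rectifiable, these
converge to it in $W^{1,1}$ \cite[Chapter~3]{Du}. Choose $\partial E_j^\pm(0)$ among
them, converging so slowly that $|u_0|>\sup|u_j-u|$ on $E_j^-(0)$ and outside $E_j^+(0)$.
The inclusions follow by comparing $u_j$ with the smooth flows $E_j^\pm$.
\end{proof}

\section{Chords and widths}\label{sectools}

\subsection{Backward continuation of chords}
Consider a smooth flow. To the arc $[p,q]$ of $\partial E(t)$, where $p<q<p+1$, we
associate its chord, its turning angle and its weighted turning angle,
\[
D=X(q,t)-X(p,t),\qquad \alpha=\theta(q,t)-\theta(p,t),\qquad
\Theta=\int_{\theta(p,t)}^{\theta(q,t)}m\,d\theta ,
\]
and the signed area $A=\frac12\int_p^q[X-X(p,t),dX]$ between the arc and the chord. The
arc is \emph{transversal} if $\alpha\notin\pi\Z$. Near such an arc, $(p,q)\mapsto D$ is a
local diffeomorphism.

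\begin{lemma}\label{lemchord}
For almost every $v\in\R^2$ the following holds. Every transversal arc with chord $v$ at
a time $\bar t>0$ belongs to a smooth family $[p(t),q(t)]$, $0<t\le\bar t$, of
transversal arcs with chord $v$. Along this family
\begin{equation}\label{action}
\frac d{dt}\Big(A-[v,X(p(t),t)]\Big)=-\Theta .
\end{equation}
\end{lemma}

\begin{proof}
By Sard's theorem we may assume that $v\ne0$ is a regular value of $(p,q,t)\mapsto D$.
The implicit function theorem continues the arc backward on a maximal interval
$(t_*,\bar t\,]$. Suppose that $t_*>0$. Modulo the period, the family accumulates at an
arc with chord $v$ at time $t_*$, which by maximality is not transversal.

Translate the curve near the first endpoint by $v$, so that it is tangent to the curve at
the second endpoint. Write the two pieces as graphs $y_1(x,t)$ and $y_2(x,t)$ over the
common tangent, with contact at $x=0$. As $m$ is $\pi$-periodic, they solve the same
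equation $y_t=b(y_x)y_{xx}$, with $b>0$, whatever their orientations. At $(0,t_*)$ the
difference $f=y_2-y_1$ therefore satisfies
\[
f=f_x=0,\qquad f_t=b(0)f_{xx}.
\]
Moreover $f_t\ne0$, since $v$ is a regular value. The zero set of $f$ is thus locally a
graph $t=t(x)$ with $t'(0)=0$ and $t''(0)=-1/b(0)<0$. Hence $f$ has no zeros near
$(0,t_*)$ with $t>t_*$, a contradiction.

In the derivative of $A$, the motion of the arc contributes $-\int V\,ds=-\Theta$, and the
translation of the chord contributes $[v,\frac d{dt}X(p(t),t)]$. This is \eqref{action}.
\end{proof}

\subsection{Curves without necks}
Let $\Gamma=\partial E$ be a smooth Jordan curve. A \emph{crosscut} is a segment which
meets $\Gamma$ exactly at its two endpoints, and does so transversally. It may lie on
either side of $\Gamma$.

\begin{definition}
A \emph{neck} is a crosscut whose length is a local minimum among the nearby parallel
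crosscuts.
\end{definition}

Let $S$ be a smooth body with positive curvature, and let $n_S(\theta)$ be the point of
$\partial S$ with normal $\nu(\theta)$. We say that $\lambda S$ \emph{rolls inside}
$\Gamma$ if $X-\lambda n_S+\lambda S\subset E$ for all $X\in\Gamma$, where $n_S$ is
evaluated at the normal of $\Gamma$ at $X$. Rolling outside is defined symmetrically.

\begin{lemma}\label{lemroll}
Assume that $\lambda r_S(\theta)|\kappa|\le1$ on $\Gamma$, and that $\Gamma$ has no neck of
length at most $\lambda\,\diam S$. Then $\lambda S$ rolls inside and outside $\Gamma$, and
\begin{equation}\label{steiner}
|E|\ge\lambda P_S(E)-\lambda^2|S| .
\end{equation}
\end{lemma}

\begin{proof}
Let $\lambda_*>0$ be the largest number such that $\lambda_*S$ rolls inside. For
$a<\lambda_*$, strict convexity shows that $X-an_S+aS$ meets $\Gamma$ only at $X$. Hence
the map $(X,a)\mapsto X-an_S$ is injective on $\Gamma\times(0,\lambda_*)$.

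Suppose that $\lambda_*<\lambda$. For $a$ close to $\lambda_*$, the curvature bound shows
that $X-an_S+aS$ contains no point of $\Gamma\setminus\{X\}$ within a fixed distance of
$X$. By compactness and maximality, some $y+\lambda_*S\subset E$ touches $\Gamma$ at two
distinct points. The curve $X-\lambda_*n_S$ is immersed, has the same tangents as
$\Gamma$, and passes twice through $y$. A transversal crossing would persist for
$a<\lambda_*$, against injectivity. So the two contact points have parallel tangents, and
they are antipodal on $y+\lambda_*S$. The segment which joins them is a crosscut. Every
nearby parallel crosscut meets the curve $X-\lambda_*n_S$, and so passes through the centre
of a translate of $\lambda_*S$ contained in $E$. It is therefore at least as long, and we
have found a neck of length at most $\lambda_*\diam S$.

This proves that $\lambda_*\ge\lambda$. The argument outside is the same. Integrating the
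Jacobian $h_S(1-ar_S\kappa)$ of the injective map above over $\Gamma\times(0,\lambda)$
gives \eqref{steiner}.
\end{proof}

\subsection{An inequality for the widths}
Let $\Gamma=\partial E$ be an analytic Jordan curve of length $\ell$. For all but finitely
many $\theta\in\PP$, the points of $\Gamma$ with normal $\pm\nu(\theta)$ have nonzero
curvature. Let $r_1\le\dots\le r_N$ be the values of $1/|\kappa|$ at these points, where
$N=N(\theta)\ge2$. We set
\[
\sigma=\sum_ir_i,\qquad \rho=1-\frac{2r_1}\sigma\in[0,1),\qquad B=\{\theta:N(\theta)\ge3\}.
\]
Thus $\sigma\,d\theta$ is the image of arclength under the Gauss map to $\PP$. The
\emph{total width} is
\begin{equation}\label{width}
w(\theta)=\frac12\int_\Gamma|X_s\cdot\nu(\theta)|\,ds
=\frac12\int_\PP|\sin(\theta-\theta')|\,\sigma(\theta')\,d\theta' .
\end{equation}
It is a norm of $\nu(\theta)$, it is at least the width of the convex hull, and
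\begin{equation}\label{elem}
w''+w=\sigma,\qquad 2w(\theta)\le\ell\le2w(\theta)+2w(\theta+\tfrac\pi2),\qquad
|E|\le w(\theta)\,w(\theta+\tfrac\pi2).
\end{equation}
Finally, let $\mu=\frac14w\sigma(1-\rho^2)$. By the Cauchy--Schwarz inequality,
\begin{equation}\label{harm}
\sum_i\frac1{r_i}\ \ge\ \frac1{r_1}+\frac{(N-1)^2}{\sigma-r_1}\ \ge\
\frac w\mu+\frac3\sigma\,\chi_B .
\end{equation}

\begin{lemma}\label{lemwidth}
Let $S$ be the body with length measure $r_1\,d\theta$. On $\PP\times\PP$ let
$d\Pi=\frac18|\sin(\theta-\theta')|\,\sigma(\theta)\sigma(\theta')\,d\theta\,d\theta'$. Then
\begin{equation}\label{ident}
P_S(E)-|S|=\int_\PP\mu\,d\theta+\frac12\iint\big(\rho(\theta)-\rho(\theta')\big)^2\,d\Pi .
\end{equation}
If $\Gamma$ has no neck shorter than $\delta\in(0,\infty]$, then
\begin{equation}\label{key}
|E|\ \ge\ \min\{1,\delta/\ell\}\,\big(P_S(E)-|S|\big).
\end{equation}
In particular, $\int_\PP\mu\,d\theta\le|E|$ if $\Gamma$ has no necks.
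\end{lemma}

\begin{proof}
Write $\tilde\rho$ for $\rho(\theta')$. Since $r_1=\frac12\sigma(1-\rho)$, formulas
\eqref{sine} and \eqref{width} give
\[
P_S(E)=\iint2(1-\tilde\rho)\,d\Pi,\qquad |S|=\iint(1-\rho)(1-\tilde\rho)\,d\Pi,\qquad
\int_\PP\mu\,d\theta=\iint(1-\rho^2)\,d\Pi .
\]
As $\Pi$ is symmetric, $P_S(E)-|S|=\iint(1-\rho\tilde\rho)\,d\Pi$, and \eqref{ident} follows.

The function $1/r_1$ agrees a.e.\ with the maximum of $|\kappa|$ over the points with normal
$\pm\nu(\theta)$, which is bounded and upper semicontinuous in $\theta$. Hence $r_1$ is a.e.\
the increasing limit of smooth positive functions $r$ such that $r(\theta)|\kappa|\le1$ on
$\Gamma$. The corresponding bodies have diameter at most $\max w\le\ell/2$, because
$r\le\sigma/2$. Apply Lemma~\ref{lemroll} to them with $\lambda=\min\{1,\delta/\ell\}$, use
$\lambda^2\le\lambda$, and pass to the limit.
\end{proof}

The next lemma describes the curves which are almost extremal for this inequality. Besides
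their shape, it controls all their tangent lines.

\begin{lemma}\label{lemrigid}
Let $m_k$ be positive continuous functions on $\PP$ which converge weakly to $m$, and let
$\omega_k=\int_\PP m_k$. Let $\Gamma_k=\partial E_k$ be analytic Jordan curves without necks,
of bounded length, with $|E_k|=\omega_k$. Assume that
\begin{equation}\label{deficit}
\int_\PP\frac{m_k^2}{w_k}\sum_i\frac1{r_{k,i}}\,d\theta-\omega_k\ \longrightarrow\ 0 .
\end{equation}
Then, up to a subsequence and translations, there is a body $K$ with cone measure $m$ such
that
\begin{equation}\label{star}
E_k\subset(1+o(1))K,\qquad X\cdot\nu\ge(1-o(1))\,h_K(\nu)\quad\text{uniformly on }\Gamma_k .
\end{equation}
\end{lemma}

\begin{proof}
\step1 By \eqref{elem}, the functions $w_k$ are bounded above and away from zero. By
\eqref{harm}, the expression in \eqref{deficit} is at least
\begin{equation}\label{three}
\int_\PP\frac{(m_k-\mu_k)^2}{\mu_k}+3\int_{B_k}\frac{m_k^2}{w_k\sigma_k}
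+\Big(\omega_k-\int_\PP\mu_k\Big).
\end{equation}
The three terms are nonnegative by Lemma~\ref{lemwidth}, so each tends to zero. The
Cauchy--Schwarz inequality gives
\begin{equation}\label{small1}
\int_\PP|m_k-\mu_k|\to0,\qquad \int_{B_k}m_k\to0,
\end{equation}
while \eqref{ident} and \eqref{key} give
\begin{equation}\label{small2}
\iint\big(\rho_k(\theta)-\rho_k(\theta')\big)^2d\Pi_k\to0,\qquad
|E_k|-P_{S_k}(E_k)+|S_k|\to0 .
\end{equation}

\step2 We show that $e_k:=\int_{B_k}\sigma_k$ tends to zero. Along a subsequence, the images
of $\sigma_k\,d\theta$ under $\theta\mapsto(\theta,\rho_k(\theta))$ converge to a measure on
$\PP\times[0,1]$. By \eqref{small2}, two points of its support with different first
coordinates have the same second coordinate. At least two first coordinates occur, by
\eqref{width} and the lower bound on $w_k$. So the support lies in $\PP\times\{\rho_0\}$ for
some $\rho_0$, and $\int|\rho_k-\rho_0|\,\sigma_k\to0$. With \eqref{small1} this yields
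\begin{equation}\label{cone}
m_k-\tfrac14(1-\rho_0^2)\,w_k\sigma_k\ \to\ 0\qquad\text{in }L^1(\PP).
\end{equation}
Since $\omega>0$ we have $\rho_0<1$. Now $e_k\to0$ follows from \eqref{small1}.

\step3 Let $C_k$ be the convex hull of $E_k$. Each direction in $\PP$ is normal to $\Gamma_k$
at two points of $\partial C_k$. Therefore, up to finitely many points, the normals to
$\Gamma_k\setminus\partial C_k$ lie in $B_k$. This set thus has length at most $e_k$. The same
is true of $\partial C_k\setminus\Gamma_k$, which consists of the chords of its components. In
particular
\begin{equation}\label{hull}
|C_k|-|E_k|\to0,\qquad P_{S_k}(C_k)-P_{S_k}(E_k)\to0 .
\end{equation}

Let $X\in\Gamma_k\setminus\partial C_k$, and let $Y$ be an endpoint of its component. The
angles between $\theta(Y)$ and $\theta(X)$ are attained on this component, so almost all of
them lie in $B_k$. Follow $\partial C_k$ from $Y$, through these normal angles, to a point $Y'$
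with normal $\nu(X)$. This path consists of points of $\Gamma_k$ with normal in $B_k$ and of
points of $\partial C_k\setminus\Gamma_k$, up to a null set. Hence $|Y-Y'|\le2e_k$, and
$|X-Y'|\le3e_k$. We conclude that
\begin{equation}\label{tangent}
X\cdot\nu\ge h_{C_k}(\nu)-3e_k\qquad\text{on all of }\Gamma_k .
\end{equation}

\step4 Up to translations and a subsequence, $C_k\to K$ and $S_k\to S$, where $K$ and $S$ are
compact and convex and $|K|=\omega$. On $\R/2\pi\Z$, the length measure of $C_k$ is at least
$r_{k,1}\,d\theta$. So the length measure of $K$ dominates that of $S$, and $K=S+\Delta$ for a
compact convex set $\Delta$. By the bilinearity of mixed area, \eqref{small2} and \eqref{hull},
\[
|\Delta|=|K|-P_S(K)+|S|=0 .
\]
Thus $\Delta$ is a segment or a point, and $K$ has a centre of symmetry, which we take as the
origin. By Step~3, $\sigma_k\,d\theta\to2r_K$ weakly, so that $w_k\to2h_K$ uniformly. Then
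\eqref{cone} gives $m=(1-\rho_0^2)h_Kr_K$, and comparing total masses we find $\rho_0=0$.
Finally, \eqref{star} follows from \eqref{tangent}.
\end{proof}

\section{Smooth anisotropies}\label{secsmooth}

In this section $E_j$ is an approximating sequence. All statements are meant for $j$ large,
and the constants do not depend on $j$. We often omit the index in computations.

\subsection{Regularity up to the extinction time}

\begin{theorem}\label{threg}
For every $\eta>0$ there is $R>0$ such that $2RW_j$ rolls inside and outside
$\partial E_j(t)$ for all $t\in[\eta,T-\eta]$. In particular $|\kappa_{\p_j}|\le1/(2R)$ at
these times.
\end{theorem}

The geometric part of the proof is contained in the following lemma.

\begin{lemma}\label{lemneck}
For every $\eta>0$ there is $\delta>0$ such that:
\begin{enumerate}
\item[(a)] for $\eta\le t<T_j$, the curve $\partial E_j(t)$ has no neck shorter than $\delta$;
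\item[(b)] for $\eta\le t\le T_j-\eta$, every arc of $\partial E_j(t)$ shorter than $\delta$
has $|\alpha|\le\pi$.
\end{enumerate}
\end{lemma}

\begin{proof}
\step1 Let $\e=\omega\eta/4$, so that $\omega_j\eta\ge3\e$. The initial parametrizations
converge uniformly to an injective map, and their derivatives are equi-integrable. Hence there
is $\delta>0$ such that two points of $\partial E_j(0)$ at distance less than $\delta$ bound an
arc of length at most $\sqrt\e$. Such an arc has $|A|\le\e/2$. We also require that
$\delta^2\le\e$ and $\delta\,\diam E_j(0)\le\e/2$.

Take a transversal arc at a time $t\ge\eta$, whose chord $v$ satisfies $|v|<\delta$ and the
conclusion of Lemma~\ref{lemchord}. Continue it backward, and let it converge to an arc of
$\partial E_j(0)$ along a sequence of times. We say that it has \emph{long origin} if the limit
has more than half the length of $\partial E_j(0)$, and \emph{short origin} otherwise. The areas
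of two complementary arcs add up to $|E_j(0)|$, and the flow stays in the convex hull of
$E_j(0)$. Integrating \eqref{action}, we obtain
\[
\Big|A+\int_0^t\Theta\,\Big|\le\e\quad\text{(short origin)},\qquad
\Big|A+\int_0^t\Theta-|E_j(0)|\,\Big|\le\e\quad\text{(long origin)}.
\]
Along the family, $\alpha$ never crosses $\pi\Z$. So $\Theta<-\omega_j$ throughout if
$\alpha<-\pi$, and $\omega_j<\Theta<2\omega_j$ throughout if $\pi<\alpha<2\pi$. Therefore
\begin{equation}\label{cases}
\begin{aligned}
&A\ge2\e &&\text{if }\alpha<-\pi,\\
&A\le-2\e &&\text{if $\pi<\alpha<2\pi$ and the origin is short},\\
&A\ge2\omega_j(T_j-t)-\e &&\text{if $\pi<\alpha<2\pi$ and the origin is long}.
\end{aligned}
\end{equation}
Any transversal arc with $|D|<\delta$ can be perturbed slightly so that this applies to it.

\step2 If (b) fails, there is an arc shorter than $\delta$ with $\pi<|\alpha|<2\pi$. It has
$|A|<\e$. This contradicts \eqref{cases}, because $T_j-t\ge\eta$.

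\step3 Suppose that there is a neck shorter than $\delta$. The length of the nearby parallel
crosscuts is an analytic function of their position. It is not constant, for otherwise the
analytic curve $\partial E_j(t)$ would coincide with a nontrivial translate of itself. So it
increases, with nonzero derivative, as we move away from the neck on either side.

Consider a crosscut which, together with an arc, bounds a bounded region. By the theorem of
turning tangents, the arc turns by $\pm\pi$ when the tangents at its ends are parallel. The
sign is $+$ if the region lies in $E_j(t)$ and $-$ if it lies outside. The turning is larger in
absolute value when the parallel crosscuts get longer as they enter the region.

If the neck is exterior, move it slightly into the bounded region which it cuts off. We get an
arc with $\alpha<-\pi$ and $A<0$, against \eqref{cases}.

If the neck is interior, choose on its two sides two nearby parallel crosscuts of the same
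length. They cut off two disjoint arcs with opposite chords, both with $\pi<\alpha<2\pi$ and
$A>0$. After a simultaneous perturbation we may apply \eqref{cases} to both, so both have long
origin. However, they stay disjoint when continued backward. Indeed, if the end of one reached
the beginning of the other, their remaining endpoints would also coincide, since the chords are
opposite and the curve is embedded. The two turning angles would then add up to $2\pi$, which
is impossible. Two disjoint arcs cannot both have more than half the length of the curve, and
(a) follows.
\end{proof}

\begin{proof}[Proof of Theorem \ref{threg}]
We work on $[\eta,T_j-\eta]$, with $\delta$ as in Lemma~\ref{lemneck}. Set $g=V/h$ and
$m_0=h(h''+h)$, so that $c_0^2\le m/m_0\le c_0^{-2}$. In this proof, integrals in $d\theta$ are
taken over all the arcs where $g>0$. By \eqref{linear}, the function $Q(t)=\int gm_0\,d\theta$
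satisfies
\[
\int_0^{T_j}Q\,dt\le P_j(E_j(0))\le C .
\]
We fix $t'\in[\eta,2\eta]$ with $Q(t')\le C$.

\step1 An arc on which $g>a$, and which turns by at most $2\pi$, has length
$\int m/(hg)\,d\theta\le2\omega_j/(c_0a)$. By Lemma~\ref{lemneck}(b) we can fix $a\ge1$ such
that every component of $\{g>a\}$ turns by at most $\pi$. For $b\ge a$ define
\[
f=(g-b)^+,\qquad F_b(x)=\int_0^x\frac{(y-b)^+}{y^2}\,dy,\qquad H_b(t)=\int F_b(g)\,m\,d\theta .
\]
As $F_b(x)\le x$, we have $H_b(t')\le C$. Both $F_b(g)$ and $f$ vanish at the endpoints of the
components of $\{g>b\}$, so \eqref{angle} and integration by parts give
\begin{equation}\label{entropy}
\begin{aligned}
H_b'=\int hf\,(V_{\theta\theta}+V)\,d\theta
&=\int\big((hf)^2-(hf)_\theta^2\big)\,d\theta+b\int fm_0\,d\theta\\
&=\int\big(f^2m_0-h^2f_\theta^2\big)\,d\theta+b\int fm_0\,d\theta .
\end{aligned}
\end{equation}
Take $b=a$. Wirtinger's inequality on intervals of length at most $\pi$, applied to the first
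line, gives $H_a'\le aQ$. Hence $H_a(t)\le C$ for $t\ge t'$.

\step2 Since $F_a(x)\ge\log(x/a)-1$, we can now fix $b$ so large that
\[
\int_{\{g>b\}}m_0\,d\theta\le\frac{c_0^2}{2\pi}\qquad\text{for }t\ge t'.
\]
On the other hand, $(\max f)^2\le\pi c_0^{-2}\int h^2f_\theta^2\,d\theta$. The second line of
\eqref{entropy} therefore gives
\[
H_b'\le-\frac{c_0^2}{2\pi}(\max f)^2+bQ .
\]
Consequently $M(t):=\max\{b,\max g(\cdot,t)\}$ satisfies $\int_{t'}^{T_j-\eta}M^2\,dt\le C$.

\step3 At a positive maximum of $g$, equation \eqref{angle} gives $mg_t\le m_0g^3$. Hence
$(\log M)'\le CM^2$ a.e. By Step~2 we have $M\le C$ at some time in $[2\eta,3\eta]$, and then
$M\le C$ on $[3\eta,T_j-\eta]$. Reversing the orientation of the curve, we get the same bound
for $-g$. Thus $\kappa_{\p_j}=V/\psi_j$ is bounded. We conclude by Lemma~\ref{lemneck}(a) and
Lemma~\ref{lemroll} with $S=W_j$, since $\eta$ is arbitrary.
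\end{proof}

\subsection{Behaviour near the extinction time}

\begin{theorem}\label{thasym}
There are $c,C>0$ such that
\begin{equation}\label{point}
P_j(E_j(t))\le C(T_j-t)^c .
\end{equation}
Moreover, the following holds along a subsequence.
\begin{enumerate}
\item[(a)] In cases {\rm(A)} and {\rm(B)} there are $t_1<T$ and $c_1>0$ such that $V\ge c_1$ on
$\partial E_j(t)$ for $t_1\le t<T_j$.
\item[(b)] In case {\rm(A)}, let $K$ be the body with cone measure $m$. For small $\tau>0$ and
$j\ge J(\tau)$ there are points $x_{j,\tau}$ such that
\[
E_j(t)\subset x_{j,\tau}+\sqrt{2(T_j-t)+o(\tau)}\;K\qquad\text{for }T-\tau\le t<T_j ,
\]
where $o(\tau)$ is independent of $j$ and $t$.
\item[(c)] In case {\rm(C)}, $\liminf_jP_j(E_j(t))^2/(T-t)$ tends to infinity as $t\to T$.
\end{enumerate}
\end{theorem}

We shall use the following barrier.

\begin{lemma}\label{lembarrier}
Let $K$ be a body with cone measure $m$. Let $G_k(t)$ be smooth flows whose coefficients $m_k$
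converge weakly to $m$, with $G_k(0)\subset(1+o(1))K$. Then
$G_k(t)\subset\sqrt{1-2t+o(1)}\,K$, uniformly over the times $t\le1/2$ at which $G_k$ is defined.
\end{lemma}

\begin{proof}
Let $K_k$ be the body with radius of curvature $m_k/h_K$. By \eqref{sine}, $h_{K_k}\to h_K$
uniformly. Choose $\e_k\to0^+$ such that $h_{K_k}<(1+\e_k)h_K$ and $G_k(0)$ lies in the interior
of $(1+\e_k)K_k$. Let $\lambda(t)^2=(1+\e_k)^2-2t/(1+\e_k)$. The boundary of $\lambda K_k$ moves
inward with speed less than $h_K/\lambda$. At a first contact with it, $\partial G_k(t)$ would
have $\kappa\ge h_K/(\lambda m_k)$, that is $V\ge h_K/\lambda$. So no contact occurs.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thasym}]
\step{1: Collapse to a point} Let $\delta$ be given by Lemma~\ref{lemneck} for $\eta=T/2$. Write
$P=P_j(E_j(t))$, which is comparable with the length $\ell$. By \eqref{linear}, \eqref{harm} and
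the Cauchy--Schwarz inequality,
\[
-P'=\int_\PP\frac{m^2}\psi\sum_i\frac1{r_i}\ \ge\ c_0\int_\PP\frac{m^2w}\mu
\ \ge\ c_0\Big(\int_\PP m\sqrt w\Big)^2\Big/\int_\PP\mu .
\]
By \eqref{elem}, $\int mw\ge c_0\int(h''+h)w=c_0\int h\sigma=c_0P$ and $w\le CP$. So
$(\int m\sqrt w)^2\ge cP$. Bounding $\int\mu$ by Lemma~\ref{lemwidth}, we get
\[
P'\le-\frac{c\min\{P,1\}}{T_j-t}\qquad\text{for }t\ge T/2,
\]
which implies \eqref{point}. In particular there is $t_*<T$ such that $\ell<\delta$ for
$t\ge t_*$. From then on the curves have no necks at all.

\step{2: A monotone functional} Define
\[
\F_j(t)=\int_\PP m_j\log w\,d\theta-\frac{\omega_j}2\log|E_j(t)| .
\]
The width $w(\theta)$ is the sum of the local maxima of $X\cdot\nu(\theta)$ minus the sum of its
local minima. Since $X_t=mX_{ss}$, it follows that $w_t=-m\sum_i1/r_i$ for a.e.\ $\theta$. Hence
\begin{equation}\label{diss}
-2(T_j-t)\,\F_j'(t)=2(T_j-t)\int_\PP\frac{m_j^2}w\sum_i\frac1{r_i}\,d\theta-\omega_j .
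\end{equation}
This is the expression in \eqref{deficit} for the set $E_j(t)/\sqrt{2(T_j-t)}$, whose area is
$\omega_j$. By \eqref{three} it is nonnegative for $t\ge t_*$.

By \eqref{elem}, the nonincreasing functions $\F_j$ are locally uniformly bounded on $[t_*,T)$. We
pass to a subsequence which converges pointwise to a function $\F$. If $\F$ is bounded below, then
$\F(T-2\tau)-\F(T-\tau)\to0$ as $\tau\to0$. In that case, for $j\ge J(\tau)$ there is a time
\begin{equation}\label{good}
t_{j,\tau}\in[T-2\tau,T-\tau]\quad\text{at which \eqref{diss} is }o(1).
\end{equation}
Here and below $o(1)$ tends to zero as $\tau\to0$, uniformly in $j\ge J(\tau)$. We increase
$J(\tau)$ when needed, and in particular we assume that $|T_j-T|=o(\tau)$.

\step{3: Case {\rm(C)}} Suppose that (c) fails. Then there is a sequence $\tau\to0$ such that, for
each of its terms, $P_j(E_j(T-2\tau))^2\le C\tau$ for infinitely many $j$. By \eqref{elem},
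$w\ge c\sqrt\tau$ at these times, so $\F$ is bounded below. The perimeter decreases, so the
rescaled curves at the times \eqref{good} have bounded length. Lemma~\ref{lemrigid} produces a body
with cone measure $m$, against Theorem~\ref{thBLYZ}.

\step{4: Compactness in case {\rm(A)}} There are $\gamma>0$ and $\beta<1/2$ such that every interval
of length $2\gamma$ has $m_j$-mass at most $\beta\omega_j$. Let $b=w(\theta_0)$ be the minimum of
$w$, and let $a=w(\theta_0+\pi/2)$. Since $w$ is a norm,
\[
a\,|\sin(\theta-\theta_0)|\le w(\theta)+b\le2w(\theta).
\]
We use this bound where $|\theta-\theta_0|\ge\gamma$, and $w\ge b$ elsewhere. It follows that
$\int m_j\log w\ge\omega_j(\beta\log b+(1-\beta)\log a)-C$. As $b\ge|E_j|/a$ and $\ell\le4a$,
\[
\F_j\ \ge\ \omega_j\Big(\frac12-\beta\Big)\log\frac{\ell^2}{|E_j|}-C .
\]
Thus $\F$ is bounded below, and $\ell^2\le C|E_j|$ for $t\ge t_*$. In this case we set
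$\Lambda_{j,\tau}=\mathrm{Id}$.

\step{5: Compactness in case {\rm(B)}} Let $\theta_1,\theta_2$ be the atoms of $m$, and let $K$ be
the rhombus of area $\omega$ with these normals. For $t$ in a compact subset of $[t_*,T)$ the
functions $\log w$ are equi-Lipschitz in $\theta$. Hence
\[
\F_j-\frac\omega2\log\frac{w(\theta_1)w(\theta_2)}{|E_j|}\ \to\ 0\qquad\text{as }j\to\infty,
\]
locally uniformly in $t$. Since $|E_j|\le Cw(\theta_1)w(\theta_2)$, the function $\F$ is bounded
below. Since $\F_j\le\F_j(t_*)$, we also have $w(\theta_1)w(\theta_2)\le C|E_j|$ at the times
\eqref{good}.

Let $\Lambda_{j,\tau}$ be the linear map of determinant one which stretches the two side directions
of $K$ so that $w(\theta_1)$ and $w(\theta_2)$ become equal at time $t_{j,\tau}$. It preserves their
product, so the transformed curve satisfies $\ell^2\le C|E_j|$. For fixed $\tau$ these maps range in
a compact set, and they leave $m$ invariant. Increasing $J(\tau)$, we may therefore assume that the
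transformed coefficients converge weakly to $m$ as $\tau\to0$. The absence of necks is affinely
invariant. So is \eqref{diss}, because the integral there equals $-\int(w_t/w)\,m_j\,d\theta$, and
corresponding widths differ by a factor which does not depend on time.

\step{6: Conclusion} In cases (A) and (B), let $\lambda^2=2(T_j-t_{j,\tau})$ and consider the smooth
flow
\[
G(t)=\lambda^{-1}\Lambda_{j,\tau}\big(E_j(t_{j,\tau}+\lambda^2t)-x_{j,\tau}\big),\qquad0\le t<1/2 .
\]
Lemma~\ref{lemrigid} applies to $G(0)$ along every sequence with $\tau\to0$ and $j\ge J(\tau)$. By
Theorem~\ref{thBLYZ}, and by our normalization in case (B), the limit body is always $K$. So, for
suitable points $x_{j,\tau}$, the set $G(0)$ satisfies \eqref{star} uniformly in $j\ge J(\tau)$.
Lemma~\ref{lembarrier} gives $G(t)\subset\sqrt{1-2t+o(1)}\,K$, which proves (b).

Now fix $\tau$ so small that, for all $j\ge J(\tau)$,
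\[
X\cdot\nu\ge\tfrac12h_K(\nu)\ \text{ on }\partial G(0),\qquad
G(t)\subset\tfrac14K\ \text{ for }t\ge0.49 .
\]
For $x\in\frac12K$, the function $(X-x)\cdot\nu+2tV$ is nonnegative on $\partial G(0)$. It solves
the linear parabolic equation in \eqref{linear}, so it stays nonnegative. Given $t\ge0.49$ and
$X\in\partial G(t)$, choose $x\in\frac12K$ with $x\cdot\nu=\frac12h_K(\nu)$. Then
\[
2tV\ \ge\ (x-X)\cdot\nu\ \ge\ \tfrac14h_K(\nu).
\]
Returning to $E_j$, we obtain (a) with $t_1=T-\tau/100$.
\end{proof}

\section{General anisotropies}\label{secgen}

The estimates of Section~\ref{secsmooth} hold uniformly along approximating sequences, so they pass
to the level set flow through Lemma~\ref{lemapprox}. Recall that $m$ and $\omega$ are defined in
\eqref{defm}.

\begin{theorem}\label{thmain1}
Let $\p$ and $\psi$ be arbitrary norms, and let $E_0$ be the compact set bounded by a rectifiable
Jordan curve. Let $E(t)=\{u(\cdot,t)\le0\}$ be its level set flow for \eqref{law}, and let
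$T=|E_0|/(2\omega)$.

For $0<t<T$, the set $\{u(\cdot,t)=0\}$ is a Lipschitz Jordan curve which bounds $E(t)$, and
$|E(t)|=2\omega(T-t)$. The set $E(t)$ satisfies the $RW_\p$-condition, with $R>0$ locally uniform in
$t\in(0,T)$. As $t\to T$, it shrinks to a point $x_0$. If $\psi=\po$, then $E(t)$ is a $\p$-regular
flow in a neighbourhood of every time in $(0,T)$.
\end{theorem}

\begin{theorem}\label{thmain2}
In the setting of Theorem~\ref{thmain1}, the following holds.

In cases {\rm(A)} and {\rm(B)} there is $t_1<T$ such that $E(t)$ is convex for $t_1\le t<T$, and is a
Minkowski summand of a dilate of $W_\p$. In case {\rm(A)},
\[
\frac{E(t)-x_0}{\sqrt{2(T-t)}}\ \longrightarrow\ K\qquad\text{as }t\to T
\]
in the Hausdorff distance, where $K$ is the body with cone measure $m$. In case {\rm(B)},
$E(t)=x_0+\sqrt{2(T-t)}\,K$ for $t_1\le t<T$, where $K$ is a parallelogram with sides parallel to
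those of $W_\p$. In case {\rm(C)}, $P_\p(E(t))^2/|E(t)|\to\infty$ as $t\to T$.

In particular, if $\psi=\po$ then $E(t)$ always becomes convex, and its limit shape is $W_\p$ unless
$W_\p$ is a parallelogram.
\end{theorem}

\begin{remark}
If $\p$ is crystalline and (A) or (B) holds, then every rectifiable Jordan curve becomes in finite
time a convex polygon with exactly the normals of $W_\p$. Case (C) requires a single pair of facets to
carry at least half of $m$, and never occurs for the natural mobility. We do not prove eventual
convexity in that case.
\end{remark}

\begin{proof}[Proof of Theorem \ref{thmain1}]
\step1 Let $E_j$ be an approximating sequence, let $t\in[\eta,T-\eta]$, and let $R$ be as in
Theorem~\ref{threg}. The Cahn--Hoffman field $n_j=n_{W_j}(\theta)$ satisfies
$|\partial_sn_j|=|\kappa_{\p_j}|\le1/(2R)$ and $n_j\cdot\nu\ge c_0$. So $n_j(p)\cdot\nu(q)\ge c_0/2$
whenever $p$ and $q$ lie on an arc of length $c_0R$, and these arcs are uniformly Lipschitz graphs.

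At a critical point of $\p_j(X(q)-X(p))$ off the diagonal we have $X(q)=X(p)\pm\lambda n_j(p)$, and
rolling forces $\lambda\ge4R$. Minimizing this function over the pairs at distance at least $c_0R$
along the curve, we find that the curves are uniformly bi-Lipschitz embedded. Their velocities are
bounded as well.

Hence, along a subsequence, the functions $d_j=d_{\p_j}^{E_j(t)}$ converge locally uniformly in
$\R^2\times(0,T)$. The limit $d$ is locally Lipschitz, and $d(\cdot,t)$ is the signed $\p$-distance
from a Lipschitz Jordan curve which encloses the area $2\omega(T-t)$.

\step2 Apply Step~1 to the two sequences of Lemma~\ref{lemapprox}. The two limit domains are nested
and have the same area, so they coincide. A point with $d<0$ lies in $E_j^-(t)$ for large $j$, and a
point with $d>0$ lies outside $E_j^+(t)$ for large $j$. Thus $u$ and $d$ have the same sign. The
convex hulls of the sets $E(t)$ decrease, and by \eqref{point} they shrink to a point.

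\step3 The sets $E_j(t)$ and the closures of their complements are unions of translates of $RW_j$, and
this passes to the limit. It remains to check the connectedness in Definition~\ref{defreg}.

Let $|e|<R$ and $r<R$. The curve $\{d_j=e\}$ is smooth, and $RW_j$ rolls on both of its sides. Consider
a component of $\{d_j\ge e\}\cap(x+rW_j)$ which does not contain $x$. At a point $Y$ of this component
nearest to $x$, we have $d_j(Y)=e$ and $x=Y-\lambda n_j$ with $0<\lambda\le r$. Hence $d_j(x)<e$, and
$Y$ is the unique point of $\{d_j\ge e\}$ nearest to $x$. So there is at most one component.

The set $\{d\ge e\}\cap(x+rW_\p)$ is a decreasing intersection of compact sets of this kind, with
slightly smaller $e$ and slightly larger $r$. It is therefore connected. The same holds with $d>0$ in
place of $d\ge e$, by taking an increasing union. The argument for the other side is symmetric.

\step4 Let $\psi=\po$ and $\psi_j=h_j$. At the point $x=X+d_jn_j$ of $\{|d_j|<R\}$, set $z_j=n_j(X)$.
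Then
\[
\partial_td_j=\kappa_{\p_j}(X),\qquad \Div z_j=\frac{\kappa_{\p_j}(X)}{1+d_j\kappa_{\p_j}(X)},\qquad
\Div(d_jz_j)=1+d_j\,\Div z_j .
\]
So $\Div z_j$ is bounded and $|\partial_td_j-\Div z_j|\le C|d_j|$. As in \cite{CN}, let $z$ be a
weak-$*$ limit of $z_j$. These bounds and the third identity pass to the limit. Thus
$z\cdot\nabla d=1$ and $z\in W_\p$, which means that $z\in\partial\po(\nabla d)$. Near a time $t_0$,
Definition~\ref{defreg} therefore holds with $U=\{|d(\cdot,t_0)|<R/2\}$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thmain2}]
We apply Theorem~\ref{thasym} to an approximating sequence which converges to $E(t)$. In cases (A) and
(B), for $t\ge t_1$ the set $E_j(t)$ is convex, with radius of curvature $m_j/V\le m_j/c_1$. So $E(t)$
is convex and its length measure is at most $C(h''+h)$. This means that it is a summand of $CW_\p$.

In case (A), let $j\to\infty$ in Theorem~\ref{thasym}(b). We obtain points $x_\tau$ with
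\[
E(t)\subset x_\tau+\sqrt{2(T-t)+o(\tau)}\,K\qquad\text{for }T-\tau\le t<T .
\]
Letting $t\to T$ gives $|x_\tau-x_0|=o(\sqrt\tau)$. Hence the convex set $(E(T-\tau)-x_0)/\sqrt{2\tau}$
lies in $(1+o(1))K$. It has the same area as $K$, so it converges to $K$.

In case (B), $W_\p$ is a parallelogram, and so is its summand $E(t_1)$. Write
$E(t_1)=x+\sqrt{2(T-t_1)}\,K$, with $K$ centred at the origin. Then $|K|=\omega$, so $K$ has cone
measure $m$. Lemma~\ref{lembarrier} gives $E(t)\subset x+\sqrt{2(T-t)}\,K$ for $t\ge t_1$. The areas
agree, so equality holds, and $x=x_0$.

In case (C), fix $t<T$ and parametrize $\partial E_j(t)$ with constant speed. Along a subsequence,
$X_j\to X$ weakly-$*$ in $W^{1,\infty}$ and $n_j\to n$ uniformly, with $n\in W_\p$. Therefore
\[
P_j(E_j(t))=\int_0^1[n_j,\partial_pX_j]\,dp\ \longrightarrow\ \int_0^1[n,\partial_pX]\,dp\ \le\ P_\p(E(t)),
\]
and we conclude by Theorem~\ref{thasym}(c). The last assertion of the theorem follows from
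Remark~\ref{remnat}.
\end{proof}

\end{document}
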